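\documentclass[oneside,a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\TT}{\tilde T}
\newcommand{\step}[1]{\medskip\noindent{\it #1}}

\begin{document}

\title{Ballistic RWRE satisfy Sznitman's condition $(T)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Random walk in random environment, ballisticity conditions, ellipticity.}
\subjclass[2020]{60K37, 82D30, 82C41.}

\begin{abstract}
We study random walks on $\Z^d$, $d\ge2$, in i.i.d.\ environments whose jump probabilities are only assumed to be positive. We prove that every ballistic walk of this kind satisfies Sznitman's condition $(T)$, that is, its backtracking probabilities decay exponentially. We also prove that $(T)$ holds as soon as the probability of ever backtracking a distance $L$ is bounded by a large enough power of $1/\log L$. In particular the equivalence of $(T)$, $(T')$, $(T)_\gamma$ and the polynomial condition, completed by Guerra and Ram\'\i rez under uniform ellipticity, holds for all elliptic i.i.d.\ environments. Combined with a recent theorem of OpenAI, the first result settles the strong form of the ballisticity conjecture: in a uniformly elliptic i.i.d.\ environment, directional transience is equivalent to $(T)$.
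\end{abstract}

\maketitle

\section{Introduction}

Most of what is known about the fluctuations of a directionally transient random walk in an i.i.d.\ random environment on $\Z^d$, $d\ge2$, has been proved under a quantitative form of transience. The standard hypotheses were introduced by Sznitman \cite{Sz01,Sz02}. They concern the probability of leaving a slab of width $L$ through its back side, for an open set of directions. Condition $(T)$ asks for exponential decay in $L$, condition $(T)_\gamma$ for decay like $e^{-cL^\gamma}$, and condition $(T')$ for $(T)_\gamma$ with every $\gamma<1$.

For uniformly elliptic environments these conditions coincide. After partial results in \cite{Sz02,DR11,DR12}, Berger, Drewitz and Ram\'\i rez \cite{BDR14} derived $(T')$ from polynomial decay of high enough degree, and Guerra and Ram\'\i rez \cite{GR20} derived $(T)$ from $(T')$. A preprint of Guerra \cite{G20} lowers the degree to $d-1$. Without uniform ellipticity, Campos and Ram\'\i rez \cite{CR14} obtained $(T')$ from the polynomial condition when the jump probabilities have a finite negative moment.

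All these results start from a rate of decay, and it has been conjectured that none is needed. Sznitman's conjecture that ballisticity is equivalent to $(T')$ is recorded in \cite[Conjecture 1.2]{B12}. The statement that transience in an open set of directions implies $(T)$ is called the strong form of the ballisticity conjecture in \cite{G20}. The usual form, that directional transience implies ballisticity under uniform ellipticity, was proved recently by OpenAI \cite{OA26a}.

Here we prove that ballisticity implies $(T)$, and that a logarithmic rate of decay implies $(T)$. Both statements hold for every elliptic i.i.d.\ environment, with no lower bound or moment condition on the jump probabilities. The second one removes uniform ellipticity from the theorem of \cite{GR20}. The first one, together with \cite{OA26a}, proves the strong form of the conjecture for uniformly elliptic i.i.d.\ environments.

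The main new tool is an inequality saying that, up to a logarithmic factor, the averaged exit probability from a slab behaves like a martingale along the walk. Section \ref{sec:results} contains the definitions, the results and an outline of the method. Section \ref{sec:proof} contains the proof.

\section{Notation and results}\label{sec:results}

Let $U:=\{\pm e_1,\ldots,\pm e_d\}$, let $\mathcal P$ be the set of probability vectors on $U$, and let $\Omega:=\mathcal P^{\Z^d}$. For an environment $\omega\in\Omega$, the {\it quenched law} $P_{x,\omega}$ is the law of the Markov chain $(X_n)$ which starts at $x$ and jumps from $y$ to $y+e$ with probability $\omega(y,e)$. Throughout, $d\ge2$ and $\PP$ is a law on $\Omega$ under which the vectors $\omega(x,\cdot)$ are i.i.d. The {\it annealed law} $P_x$ is the joint law of the environment and the walk. We call $\PP$ {\it elliptic} if a.s.\ $\omega(0,e)>0$ for all $e\in U$, and {\it uniformly elliptic} if these numbers are a.s.\ bounded below by a positive constant.

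The walk is {\it transient} in direction $\ell\in\mathbb S^{d-1}$ if $P_0$-a.s.\ $X_n\cdot\ell\to\infty$. It is {\it ballistic} in that direction if $P_0$-a.s.\ $\liminf_n X_n\cdot\ell/n>0$. For $s\in\mathbb R$ put
$$
T^\ell_s:=\inf\{n\ge0:X_n\cdot\ell\ge s\},\qquad \TT^\ell_s:=\inf\{n\ge0:X_n\cdot\ell\le s\}.
$$
Each of the following conditions requires the stated bound for every $\ell'$ in some neighborhood of $\ell$:
\begin{align*}
(T)_\gamma|\ell:&\qquad \limsup_{L\to\infty}L^{-\gamma}\log P_0\big[\TT^{\ell'}_{-L}<T^{\ell'}_L\big]<0,\\
(P)_M|\ell:&\qquad P_0\big[\TT^{\ell'}_{-L}<T^{\ell'}_L\big]\le L^{-M}\quad\text{for all large }L,\\
(\mathrm{Log})_M|\ell:&\qquad P_0\big[\TT^{\ell'}_{-L}<\infty\big]\le(\log L)^{-M}\quad\text{for all large }L.
\end{align*}
Condition $(T)|\ell$ is $(T)_1|\ell$, and $(T')|\ell$ means that $(T)_\gamma|\ell$ holds for all $\gamma\in(0,1)$. The second line is an asymptotic form of the polynomial condition of \cite{BDR14}.

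\begin{theorem}\label{thm:main}
Let $d\ge2$, let $\PP$ be i.i.d.\ and elliptic, and let $\ell\in\mathbb S^{d-1}$.
\begin{itemize}
\item[(a)] If the walk is ballistic in direction $\ell$, then $(T)|\ell$ holds.
\item[(b)] For any $\gamma\in(0,1)$, $M\ge2d+3$ and $M'\ge2500\,d^3$, the conditions $(T)|\ell$, $(T')|\ell$, $(T)_\gamma|\ell$, $(P)_M|\ell$ and $(\mathrm{Log})_{M'}|\ell$ are equivalent.
\end{itemize}
Under any of these hypotheses, every $\ell'$ in a neighborhood of $\ell$ satisfies
\begin{equation}\label{eq:goal}
\limsup_{L\to\infty}\frac1L\log P_0\big[\TT^{\ell'}_{-L}<\infty\big]<0 .
\end{equation}
\end{theorem}

Theorem 1.1 of the preprint \cite{OA26a} states that if $d\ge2$ and $\PP$ is i.i.d.\ and uniformly elliptic, then transience in direction $\ell$ implies ballisticity in direction $\ell$. We use it only for the next statement, whose converse part follows from \eqref{eq:goal} and fact (F1) below.

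\begin{corollary}\label{cor:main}
Let $d\ge2$ and let $\PP$ be i.i.d.\ and uniformly elliptic. The walk is transient in direction $\ell$ if and only if $(T)|\ell$ holds.
\end{corollary}

Thus, under uniform ellipticity, transience in one direction gives all moments of the regeneration times, the annealed invariance principle \cite{Sz01} and the quenched one \cite{RS09}. In this setting one can also reach polynomial decay in a shorter way, by applying the crossing estimate (5) from inside the proof of \cite{OA26a} at the successive minima of the walk. That estimate is proved under uniform ellipticity and plays no role here.

We do not know whether Corollary \ref{cor:main} holds for all elliptic environments, where transient walks can have zero speed (see \cite{ST11}). By Theorem \ref{thm:main}, a counterexample could not be ballistic and would have to violate even the logarithmic condition.

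The proof of Theorem \ref{thm:main} rests on Proposition \ref{prop:hit}. It says that a walk which is unlikely to leave a slab through the front is also unlikely to visit a site from which, on average over the environment, that exit is likely. The number of candidate sites enters only through its logarithm. A walk which backtracks must therefore either make long forward excursions, or pass through sites which have an atypical piece of environment in front of them. For a fixed site, such pieces at different distances are independent. We use this alternative twice. It shows that backtracking takes superlinear time, which for a ballistic walk forces logarithmic decay. It also turns logarithmic decay into polynomial decay. Comparing two walks up to their first meeting is an idea of Zerner and Merkl \cite{ZM01}. The proof of the zero--one law in \cite{OA26b} also replaces a union bound over endpoints by a logarithmic loss, using different martingales, and also exploits summability over scales.

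To pass from polynomial to exponential decay we use fractional moments of a quotient of exit probabilities, as in the effective criterion of \cite{Sz02}. From \cite{GR20} we take the idea of gaining independence by confining paths to disjoint slabs. The difference is that we evaluate the numerator and the denominator at opposite faces of the slab. The quotient is then essentially submultiplicative, with independent factors, and percolation estimates can take the place of uniform ellipticity.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Section \ref{sec:prelim} collects auxiliary bounds and Section \ref{sec:hit} proves the hitting estimate. Its two applications are in Sections \ref{sec:ball} and \ref{sec:poly}. Sections \ref{sec:seed} and \ref{sec:rec} give exponential decay, and Section \ref{sec:final} assembles the proof.

Given $\ell$, we call $x\cdot\ell$ the {\it height} of $x$, and we drop the superscript $\ell$ from the stopping times. One step changes the height by at most $1$. We write $B(x,r)$ for the Euclidean ball in $\Z^d$, $B(r):=B(0,r)$, and $Q(x,r):=(x+[-r,r]^d)\cap\Z^d$. Positive constants $c,C$ may depend on $d$, $\PP$, $\ell$ and on fixed parameters, and may change from line to line.

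We cut the trajectory into {\it moves of size $r$}: the first move starts at time $0$, and a move ends, and the next one starts, as soon as the height differs by at least $r$ from its value at the start of the move. A completed move goes either up or down.

Two observations are used repeatedly. First, given $X_0,\ldots,X_n$, the environment outside $\{X_0,\ldots,X_{n-1}\}$ has its original law. Second, for a stopping time $\sigma$, a finite set $V$ and an event $E$ of the environment and the path, the quenched Markov property gives
\begin{equation}\label{eq:union}
P_0\big[\sigma<\infty,\ X_\sigma\in V,\ (\omega,X_{\sigma+\cdot})\in E\big]\le\sum_{x\in V}P_x[E].
\end{equation}

\subsection{Preliminary estimates}\label{sec:prelim}

Let $D:=\inf\{n:X_n\cdot\ell<X_0\cdot\ell\}$ and
$$
p:=P_0[D=\infty],\qquad u(L):=P_0[T_L<D].
$$
A time $n\ge1$ is a {\it record} if the height of $X_n$ exceeds all earlier heights. It is a {\it regeneration} if, in addition, no later height is smaller. The next two facts go back to \cite{SZ99,ZM01}. They are proved in this form, for elliptic environments and arbitrary $\ell$, in \cite[Section 2]{OA26b}.

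\begin{itemize}
\item[(F1)] Almost surely, $\inf_nX_n\cdot\ell>-\infty$ implies $X_n\cdot\ell\to\infty$.
\item[(F2)] If the walk is transient in direction $\ell$, then $p>0$ and there are a.s.\ infinitely many regenerations $\tau_1<\tau_2<\cdots$. The path $X_{\tau_1+\cdot}-X_{\tau_1}$ has law $P^+:=P_0[\,\cdot\,|D=\infty]$. Under $P^+$ the pieces between the times $0,\tau_1,\tau_2,\ldots$, translated to start at the origin, are i.i.d.
\end{itemize}

Suppose the walk is transient in direction $\ell$. Let $S$ be the number of records in $(0,\tau_1]$. Let $w_i$ be the $P_0$-probability that the $i$-th record precedes $D$, with $w_0:=1$. Then $w_i\downarrow p$, and $w_i$ is also the $P^+$-probability that the $i$-th record is a regeneration. Decomposing at the last regeneration among the first $i$ records,
\begin{equation}\label{eq:renewal}
\sum_{j=0}^iw_{i-j}\,P^+[S>j]=1 .
\end{equation}
Hence $E^+[S]\le1/p$, and then $E^+[S]=1/p$ by dominated convergence. Since $X_{\tau_1}\cdot\ell\le S$, the law of large numbers yields:

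\begin{itemize}
\item[(F3)] If the walk is ballistic in direction $\ell$, then $E^+[\tau_1]<\infty$, and $X_n/n$ converges a.s.\ to a deterministic $v$ with $v\cdot\ell>0$.
\end{itemize}

From here to the end of Section \ref{sec:rec} we assume that
\begin{equation}\label{eq:standing}
\begin{gathered}
\text{the walk is transient in all directions of a neighborhood of $\ell$, and}\\
\text{$\ell$ is a positive multiple of a vector of positive integers.}
\end{gathered}
\end{equation}
In particular the walk a.s.\ leaves every slab. Let $\lambda_L(x)$ be the $P_{x,\omega}$-probability of reaching the complement of $B(x,L^3)$ along a path whose heights differ from $x\cdot\ell$ by less than $4L$. A version of the next bound appears in \cite[Section 2]{OA26a}.

\begin{lemma}\label{lem:lateral}
For large $L$, $\EE[\lambda_L(0)]\le e^{-cL^2}$. Consequently $\PP[\lambda_L(0)>e^{-L^{3/2}}]\le e^{-cL^2}$.
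\end{lemma}

\begin{proof}
Fix $\delta>0$ so small that, for each of the $2d$ vectors $g=\ell\pm\delta e_i$, the walk is transient in the directions of $g$ and $\ell-\delta g$. On the event in question, $X_n\cdot g$ reaches $cL^3$ for one such $g$ while the height stays in $(-4L,4L)$. By (F2), for large $L$ the event
$$
\{X_n\cdot g\ge0\text{ and }X_n\cdot(\ell-\delta g)\ge-L\text{ for all }n\}
$$
has probability at least $c$. On it, the height has grown by $8L$ once $X_n\cdot g$ has grown by $9L/\delta$. At the first passage of $X_n\cdot g$ over a positive multiple of $10L/\delta$, the translate of this event involves only unexplored sites. So each such passage is followed by the next one inside the slab with conditional probability at most $1-c$. At least $cL^2$ passages are needed.
\end{proof}

Call a site $x$ {\it open} if $\min_e\omega(x,e)\ge\kappa$, and {\it closed} otherwise. By ellipticity, closed sites have arbitrarily small density when $\kappa>0$ is small. A {\it $*$-path} has steps of sup-norm $1$, and diameters are measured in the sup-norm. A set is {\it $r$-sound} if it contains no $*$-path of $r$ distinct closed sites. An {\it oriented} path has steps in $\{e_1,e_2\}$. Let $N_r$ be the supremum of the number of sites of open oriented paths which start in
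$$
\Sigma_r:=\{-ie_1-(r-i)e_2:0\le i\le r\}.
$$
We fix $\kappa$ so small that, for all finite $V$, $r\ge1$ and $k\ge0$,
\begin{equation}\label{eq:perc}
\PP[V\text{ is not $r$-sound}]\le|V|e^{-r},\qquad \PP[k\le N_r<\infty]\le Ce^{-c(r+k)} .
\end{equation}
The first bound follows by counting paths. The second is the standard contour estimate for oriented percolation of high density \cite[Section 10]{D84}.

\begin{lemma}\label{lem:connect}
Let $Q$ be an $r$-sound cube.
\begin{itemize}
\item[(i)] Any two connected sets $A,A'\subset Q$ of diameter at least $r$ are joined by a path of open sites in $Q$.
\item[(ii)] If $A$ is as in {\rm(i)} and $Q(x,r)\subset Q$, then the walk from $x$ reaches $A$ before leaving $Q$ with quenched probability at least $\kappa^{|Q|}$. If all sites of $A$ are open, the same bound holds for reaching any prescribed site of $A$.
\end{itemize}
\end{lemma}

\begin{proof}
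If (i) fails, take a minimal set $W$ of closed sites which meets every path in $Q$ from $A$ to $A'$. We use the following result of Tim\'ar \cite{T13}: if the cycle space of a graph is generated by cycles which are cliques in a larger graph, then minimal vertex cutsets between two vertices are connected in the larger graph. Apply it to $Q$ with two extra vertices, one joined to all of $A$ and one to all of $A'$. Unit squares and triangles generate the cycle space, so $W$ is $*$-connected.

Since $Q$ is $r$-sound, $W$ lies in a box $Q'$ of diameter less than $r$. As $d\ge2$, the set $Q\setminus Q'$ is connected. It meets both $A$ and $A'$, a contradiction.

For (ii), apply (i) to the trace of the walk stopped at distance $r$ from $x$. By that time the walk has a.s.\ visited a site joined to $A$ by an open path in $Q$. From the first such site it follows a prescribed self-avoiding open path with probability at least $\kappa^{|Q|}$.
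\end{proof}

The restart argument in the next proof is the one used for the inverse moment bound in \cite[Section 2]{OA26a}.

\begin{lemma}\label{lem:forward}
For large integers $L$ and integers $r$ with $(\log L)^2\le r\le L^{1/(d+1)}$,
$$
\PP\Big[P_{0,\omega}\big[T_L<\TT_{-3dr}\big]<e^{-Cr^{d+1}}\Big]\le e^{-cr}.
$$
\end{lemma}

\begin{proof}
For integers $k\ge0$, the number $m_k:=P_{0,\omega}[T_k<\TT_{-3dr}]$ depends only on sites of height less than $k$. Put $k_0:=0$ and $k_{i+1}:=\inf\{k>k_i:m_k<\frac p2m_{k_i}\}$. On $\{k_i=k\}$, let $\mu$ be the quenched law of $X_{T_k}$ given $T_k<\TT_{-3dr}$. Then
$$
\inf_jm_j\ge m_k\sum_x\mu(x)P_{x,\omega}[D=\infty].
$$
Given the environment at heights less than $k$, the sum lies in $[0,1]$ and has mean $p$. So it is at least $p/2$ with probability at least $p/2$. Hence $\PP[k_r<\infty]\le(1-p/2)^r$.

Outside an event of probability $e^{-cr}$, we therefore have $k_r=\infty$, the ball $B(2L^3)$ is $r$-sound, and $\lambda_L(0)\le e^{-L^{3/2}}$. Apply Lemma \ref{lem:connect}(ii) at $x=X_{T_k}$, with $Q=Q(x,2r)$ and $A=\{x+ie_1:r\le i\le2r\}$. This gives
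$$
m_{k+1}\ge\kappa_r\big(m_k-e^{-L^{3/2}}\big)\quad\text{for }k<L,\qquad\kappa_r:=\kappa^{(4r+1)^d}.
$$
Since $(p\kappa_r/4)^r\ge e^{-CL}$, induction gives $m_{k_i}\ge(p\kappa_r/4)^i$ whenever $k_i\le L$. It follows that $m_L\ge(p\kappa_r/4)^r$.
\end{proof}

\subsection{Hitting estimate}\label{sec:hit}

The following inequality uses only independence between sites.

\begin{proposition}[Hitting estimate]\label{prop:hit}
Let $\nu$ be a product probability measure on $\Omega$, whose factors need not be equal. Let $P$ be the joint law of $\omega\sim\nu$ and $X\sim P_{x,\omega}$. For $s<x\cdot\ell<t$ put
$$
h(y):=P_{y,\omega}[T_t<\TT_s],\qquad\beta:=\int h(x)\,d\nu .
$$
Let $A$ be a finite set of sites with heights in $(s,t)$, such that $\int h(z)\,d\nu\ge\delta$ for all $z\in A$. Then for every $\varepsilon>0$,
$$
P\big[X\text{ visits $A$ before }T_t\wedge\TT_s\big]\le\frac\beta\varepsilon\log\frac e\beta+2|A|\,e^{-\delta/(2\varepsilon)} .
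$$
\end{proposition}

\begin{proof}
Let $Y$ be the walk stopped at $T_t\wedge\TT_s$. Let $\mathcal F_n:=\sigma(Y_0,\ldots,Y_n)$, $R_n:=\{Y_0,\ldots,Y_n\}$ and $R_{-1}:=\emptyset$.

\step{Step 1: a maximal inequality.}
Put $h^*:=\sup_nh(Y_n)$ and $H_n:=E[h^*|\mathcal F_n]$. For fixed $\omega$, $h(Y_n)$ is a martingale with values in $[0,1]$. So $P[h^*\ge y]\le\beta/y$ for $y>0$, and $E[h^*]\le\beta\log(e/\beta)$. The maximal inequality for the martingale $H$ gives
\begin{equation}\label{eq:maxH}
P\big[\sup_nH_n>\varepsilon\big]\le\frac\beta\varepsilon\log\frac e\beta .
\end{equation}

\step{Step 2: a decreasing process.}
Fix $z\in A$. For a finite set $R$, let $h_R$ be the $P_{z,\omega}$-probability that $T_t<\TT_s$ and that $R$ is not visited up to time $T_t$. It depends only on the environment outside $R$. By the strong Markov property,
$$
h_R\le h(z)\le h_R+\max_Rh .
$$
Let $G(R):=\int h_R\,d\nu$. Given $\mathcal F_n$, the environment outside $R_{n-1}$ has its original law. Therefore
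$$
G(R_{n-1})\le E[h(z)|\mathcal F_n]\le G(R_n)+H_n .
$$
Use the lower bound at time $n$ and the upper bound at a time $n'\ge n$, and condition on $\mathcal F_n$. This yields
\begin{equation}\label{eq:potential}
E\big[G(R_{n-1})-G(R_{n'})\,\big|\,\mathcal F_n\big]\le H_n .
\end{equation}

\step{Step 3: exponential moments.}
Define
$$
\xi_n:=\big(G(R_{n-1})-G(R_n)\big)\mathbf 1_{\{\max_{k\le n}H_k\le\varepsilon\}},\qquad W_n:=\sum_{k\ge n}\xi_k .
$$
The $\xi_n$ are nonnegative and adapted, and \eqref{eq:potential} gives $E[W_n|\mathcal F_n]\le\varepsilon$. We now argue as in Khas'minskii's lemma. From $W_n^m\le m\sum_{k\ge n}\xi_kW_k^{m-1}$ and induction on $m$, we get $E[W_n^m|\mathcal F_n]\le m!\,\varepsilon^m$. Hence $E[e^{W_0/(2\varepsilon)}]\le2$.

If $Y$ visits $z$, then $G(R_n)=0$ for large $n$. If also $\sup_nH_n\le\varepsilon$, then $W_0=G(\emptyset)\ge\delta$. This has probability at most $2e^{-\delta/(2\varepsilon)}$. Sum over $z\in A$ and add \eqref{eq:maxH}.
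\end{proof}

We apply the proposition to successive layers of a backtracking path. Fix integers $\rho\ge2$ and $R>3\rho$. For $b\in3\rho\Z$ let
$$
h_b(x):=P_{x,\omega}[T_{b+R}<\TT_b],\qquad\mathcal G_b:=\sigma\big(\omega(x,\cdot):x\cdot\ell>b+3\rho\big).
$$
A site $z$ with height in $(b+\rho,b+2\rho)$ is called {\it $(\rho,R)$-blocked} if $\EE[h_b(z)|\mathcal G_b]\le p/2$, and {\it $(\rho,R)$-clear} otherwise. Sites lying in no such strip are neither blocked nor clear.

\begin{lemma}\label{lem:blocked}
The event that $z$ is $(\rho,R)$-blocked depends only on sites with height in $(z\cdot\ell+\rho,\,z\cdot\ell+R)$. Its probability is at most
$$
\frac2p\min\big\{u(\rho)-u(R),\ P_0[\TT_{-\rho}<\infty]\big\}.
$$
\end{lemma}

\begin{proof}
The conditional expectation involves only heights in $(b+3\rho,b+R)$, which gives the first claim. Next, $\EE[1-h_b(z)]\le P_0[\TT_{-\rho}<\infty]$, and Markov's inequality gives one of the two bounds.

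For the other, put $a_L:=P_{z,\omega}[T_{z\cdot\ell+L}<D]$. Then $a_R\le h_b(z)$ and $a_R\le a_\rho$, and $a_\rho$ is independent of $\mathcal G_b$. So $u(\rho)-\EE[a_R|\mathcal G_b]$ is nonnegative and has mean $u(\rho)-u(R)$. Since $u(\rho)\ge p$, it is at least $p/2$ when $z$ is blocked.
\end{proof}

Consider a walk started at a site $y$ of height at least $b+3\rho$, and let $\sigma_b:=\TT_{b+3\rho}$. Let $\mathcal H_b$ be generated by $\mathcal G_b$ and the path stopped at $\sigma_b$. Given $n$, define two events, both contained in $\{\sigma_b<\infty\}$:
\begin{itemize}
\item $\mathcal E_b$: after $\sigma_b$, the walk reaches height at least $b+R$ before time $\TT_b$;
\item $\mathcal C_b$: after $\sigma_b$, and before its height leaves $(b,b+R)$, the walk visits a $(\rho,R)$-clear site of $B(n^3)$ with height in $(b+\rho,b+2\rho)$.
\end{itemize}
The $\sigma$-fields $\mathcal H_b$ increase as $b$ decreases, and $\mathcal E_b,\mathcal C_b\in\mathcal H_{b-3\rho}$.

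\begin{lemma}\label{lem:layer}
There is $C$ such that, with $\Gamma:=C\log n\log\log n$, for all large $n$ and all $\rho,R,b,y$ as above,
$$
P_y[\mathcal C_b|\mathcal H_b]\le\Gamma\,P_y[\mathcal E_b|\mathcal H_b]+\frac1{50},\qquad
P_y[\mathcal C_b\setminus\mathcal E_b|\mathcal H_b]\le1-\frac1{2\Gamma}.
$$
\end{lemma}

\begin{proof}
Given $\mathcal H_b$, on $\{\sigma_b<\infty\}$, the environment has a product law: it is frozen above height $b+3\rho$ and has its original law elsewhere. Apply Proposition \ref{prop:hit} with $x=X_{\sigma_b}$, with $A$ the set of clear sites in the definition of $\mathcal C_b$, and with $\delta=p/2$ and $\varepsilon=p/(16d\log n)$. Here $\beta=P_y[\mathcal E_b|\mathcal H_b]$ and $2|A|e^{-\delta/(2\varepsilon)}\le Cn^{-d}$.

By concavity, $\beta\log(e/\beta)\le\beta\log(1/\eta)+\eta$ for all $\eta>0$. The choice $\eta=(\log n)^{-2}$ gives the first inequality. The second follows from $\min\{1-\beta,\Gamma\beta+1/50\}\le1-1/(2\Gamma)$.
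\end{proof}

\subsection{From ballisticity to logarithmic decay}\label{sec:ball}

We first show, under \eqref{eq:standing} alone, that backtracking is slow.

\begin{proposition}\label{prop:slow}
For all $A,M\ge0$ and all large integers $n$,
$$
P_0\big[\TT_{-n}<n(\log n)^A\big]\le n^{-M}.
$$
\end{proposition}

\begin{proof}
Call $A$ admissible if the claim holds for every $M$. Clearly $0$ is admissible. It suffices to find $\eta=\eta(d)>0$ such that $A+\eta$ is admissible whenever $A$ is. So let $A$ be admissible. In Steps 1 and 2 we prove that for large $n$
\begin{equation}\label{eq:gain}
P_0\big[\TT_{-n}\le n(\log n)^{A+2\eta}\big]\le n^{-4d-8}.
\end{equation}
Step 3 improves the exponent on the right.

\step{Step 1: three likely events.}
Let $K:=\lceil(\log n)^{3\eta}\rceil$ and $\rho_j:=K^j\lceil n^{1/4}\rceil$. Let $J$ be the largest $j$ with $\rho_j\le\sqrt n$, so that $J\sim\log n/(12\eta\log\log n)$. For $1\le j\le J$, {\it level $j$} refers to the pair $(\rho,R)=(\rho_j,\rho_{j+1})$. There are $k_j:=\lfloor n/(3\rho_j)\rfloor$ values $b\in3\rho_j\Z$ with $-n\le b<0$. Let $F_j$ be the number of them for which $\mathcal E_b$ occurs, and $G_j$ the number for which $\mathcal C_b$ occurs. Consider the following events.
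\begin{itemize}
\item[(i)] No site of $B(n^3)$ is blocked at more than $J/20$ levels.
\item[(ii)] $G_j\le\Gamma F_j+k_j/25$ for all $j\le J$.
\item[(iii)] If $k\ge n^{1/4}$ is an integer and the height falls by at least $k$ between two times in $[0,n^2]$, then these times differ by at least $k(\log k)^A$.
\end{itemize}

By Lemma \ref{lem:blocked}, a site is blocked at the different levels independently. The probabilities telescope, and their sum is at most $2/p$. With $m:=\lceil J/20\rceil$, event (i) therefore fails with probability at most
$$
Cn^{3d}\,\frac{(2/p)^m}{m!}=n^{3d-1/(240\eta)+o(1)} .
$$
Fix $\eta:=1/(3000d)$, so that this is at most $n^{-4d-9}$.

By Lemma \ref{lem:layer}, the variables $\mathbf 1_{\mathcal C_b}-\Gamma\mathbf 1_{\mathcal E_b}-1/50$ are supermartingale differences as $b$ decreases. Since $k_j\ge\sqrt n/4$, Azuma's inequality shows that (ii) fails with probability at most $e^{-n^{1/3}}$. By \eqref{eq:union} and the admissibility of $A$, (iii) fails with probability smaller than any power of $n$.

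\step{Step 2: adding up the excursions.}
Suppose that (i)--(iii) hold and $\TT_{-n}\le n^2$. Let $z_k:=X_{\TT_{-k}}$ for $1\le k\le n$. For each level $j$ and each of the $k_j$ values of $b$, the site $z_k$ has height in $(b+\rho_j,b+2\rho_j)$ whenever $b+\rho_j<-k<b+2\rho_j$. This gives at least $0.3\,nJ$ pairs $(j,k)$. By (i), $z_k$ is clear at level $j$ for at least $nJ/4$ of them. For such a pair, the corresponding event $\mathcal C_b\cup\mathcal E_b$ occurs. Hence $\sum_j\rho_j(F_j+G_j)\ge nJ/4$, and (ii) yields
\begin{equation}\label{eq:manyruns}
\sum_{j=1}^J\rho_jF_j\ge\frac{nJ}{5(\Gamma+1)} .
\end{equation}

For $0\le k<n$, let $f_k$ be the integer part of the largest fall of the height during $[\TT_{-k},\TT_{-k-1}]$. If $\mathcal E_b$ occurs at level $j$, then $f_k\ge\rho_{j+1}/2$ for some $k$ with $b<-k\le b+3\rho_j$. So at least $F_j$ indices $k$ have $f_k\ge\rho_{j+1}/2$. Summing a geometric series,
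$$
K\sum_{j=1}^J\rho_jF_j\le\sum_k\ \sum_{j\ge1:\,\rho_{j+1}\le2f_k}\rho_{j+1}\le4\sum_{k:\,f_k\ge n^{1/4}}f_k .
$$
With (iii) and \eqref{eq:manyruns}, this gives
$$
\TT_{-n}\ge c\,(\log n)^A\,\frac{KnJ}{\Gamma}\ge c\,n\,\frac{(\log n)^{A+3\eta}}{(\log\log n)^2},
$$
and \eqref{eq:gain} follows.

\step{Step 3: improving the probability.}
Let $N$ be large and $n:=\lfloor\sqrt N\rfloor$. Take $\lfloor N/(n+1)\rfloor$ disjoint open strips of width $n+1$ between the heights $-N$ and $0$. On $\{\TT_{-N}<\infty\}$, consider for each strip the piece of path which ends at the first arrival at or below its lower face, and starts right after the last previous visit at or above its upper face. These passages follow one another in time. Each uses only the environment of its strip and falls by at least $n$.

Call a passage quick if it lasts at most $n(\log n)^{A+2\eta}$. If $\TT_{-N}<N(\log N)^{A+\eta}$, then all but $o(n)$ passages are quick. In particular at least $M$ are, for any fixed integer $M$. There are at most $(CN^{2d+2})^M$ choices for the starting times and sites of $M$ passages. By the quenched Markov property, independence of the strips and \eqref{eq:gain}, each choice has probability at most $n^{-(4d+8)M}$. The total is at most $N^{-M}$ for large $N$.
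\end{proof}

\begin{proposition}\label{prop:balllog}
If the walk is ballistic in direction $\ell$, then for every $M$ we have $u(L)-p\le(\log L)^{-M}$ for all large $L$.
\end{proposition}

\begin{proof}
The time $\tau_1$ is found by successive trials. The first candidate is the first record. A candidate fails when the height drops below its value at the candidate, and the first record after that is the next candidate. Each candidate succeeds with conditional probability $p$. From a failed candidate to the next one, the maximal height grows by at most $1$ plus the size of a fall that occurs in between.

So if $X_{\tau_1}\cdot\ell>n$ and at most $(\log n)^2$ candidates fail, the height falls by at least $n':=\lfloor n/(2(\log n)^2)\rfloor$ before $\tau_1$. For any $A>1$ and large $n$, \eqref{eq:union} and Proposition \ref{prop:slow} give
\begin{multline*}
P_0\big[X_{\tau_1}\cdot\ell>n,\ \tau_1\le n(\log n)^A\big]\\
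\le(1-p)^{(\log n)^2}+Cn^{2d+2}P_0\big[\TT_{-n'}<n'(\log n')^{A+3}\big]\le n^{-2}.
\end{multline*}
By (F3) and Markov's inequality, $P^+[X_{\tau_1}\cdot\ell>n]\le C/(n(\log n)^A)$.

Since $\ell$ is a multiple of an integer vector, each record raises the maximum by at least a fixed amount. Thus $S\le CX_{\tau_1}\cdot\ell$, and
$$
\varepsilon_i:=\sum_{j>i}P^+[S>j]\le C(\log i)^{1-A}.
$$
As $(w_i)$ is nonincreasing, \eqref{eq:renewal} gives $w_i(1/p-\varepsilon_i)\le1$, so $w_i-p\le\varepsilon_i$. Finally $u(L)\le w_{\lfloor L\rfloor}$, and $A$ is arbitrary.
\end{proof}

\subsection{From logarithmic to polynomial decay}\label{sec:poly}

\begin{proposition}\label{prop:poly}
Suppose that for all large $L$
\begin{equation}\label{eq:loghyp}
\min\big\{u(L)-p,\ P_0[\TT_{-L}<\infty]\big\}\le(\log L)^{-2500d^3}.
\end{equation}
Then $P_0[\TT_{-n}<T_n]\le n^{-250d^2}$ for all large integers $n$.
\end{proposition}

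\begin{proof}
We will find, on a backtracking path, a site which is blocked at all levels. Call an event negligible if its probability decays faster than any power of $n$.

\step{Step 0: scales and descents.}
Put $\Lambda:=\lceil(\log n)^{2d+5}\rceil$ and $\rho_j:=\Lambda^j\lceil\sqrt n\rceil$. Let $J$ be the largest $j$ with $\rho_j\le n$, so that $J\sim\log n/((4d+10)\log\log n)$. Level $j$ again refers to the pair $(\rho_j,\rho_{j+1})$. Cut the walk into moves of size $\rho_0$. A {\it $j$-descent} is a piece of path which falls by $\rho_j/3$ from its initial height before rising by $\rho_j/3$ above it, stopped at that moment. We need a deterministic fact.
\begin{itemize}
\item[($\ast$)] Let $j\ge1$. A piece of the trajectory going from height at least $s+\rho_j$ to height at most $s$ contains a $j$-descent which begins at the start of a move and has all its heights in $(s,s+\rho_j)$.
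\end{itemize}
Indeed, let $t_1$ be the first time in the piece with height at most $s$. Let $t_0$ be the last earlier time with height at least $s+\rho_j$. From $t_0$ until the next start of a move, the height stays above $s+\rho_j-2\rho_0-1\ge s+2\rho_j/3$. From that start it cannot rise by $\rho_j/3$ before $t_1$, and it falls by $\rho_j/3$ strictly before $t_1$.

\step{Step 1: exceptional descents.}
Let $j\ge1$ and start a walk at a site $y$. There are at least $\Lambda/9-2$ values $b\in3\rho_j\Z$ with
$$
y\cdot\ell-\rho_{j+1}/3\le b\le y\cdot\ell-3\rho_j .
$$
If the walk begins with a $(j+1)$-descent, then none of the corresponding events $\mathcal E_b$ of level $j$ occurs. Call the descent {\it exceptional} if all the corresponding events $\mathcal C_b$ occur. By Lemma \ref{lem:layer}, the $P_y$-probability of beginning with an exceptional $(j+1)$-descent is at most
\begin{equation}\label{eq:exceptional}
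\Big(1-\frac1{2\Gamma}\Big)^{\Lambda/9-2}\le e^{-(\log n)^{2d+3}} .
\end{equation}
Suppose a $(j+1)$-descent lies in $B(n^3)$ and is not exceptional. Then for some $b$, all sites with height in $(b+\rho_j,b+2\rho_j)$ which it visits between its times $\sigma_b$ and $\TT_b$ are blocked. By ($\ast$), it contains a $j$-descent, beginning at the start of a move, {\it all} of whose sites are blocked at level $j$.

\step{Step 2: the number of moves.}
Apply Lemma \ref{lem:forward} with $L=2n$ and $r=\lceil(\log2n)^2\rceil$. Outside a negligible set of environments, the walk from any site of $B(n^3)$ rises by $2n$ before falling by $3dr$ with probability at least $\pi:=e^{-C(\log n)^{2d+2}}$.

Stop the walk when it leaves $B(n^3)$ or its height leaves $(-n,n)$. Fix an integer $i$. Whenever a move starts at a height in $[i,i+1)$, with probability at least $\pi$ no further down move starting in $[i,i+1)$ is completed by the stopped walk. So the expected number of completed down moves is at most $Cn/\pi$. The number of completed up moves is at most $n+1$ plus twice the number of down moves. Hence, outside a negligible event, the stopped walk starts at most $\pi^{-2}$ moves.

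\step{Step 3: conclusion.}
By \eqref{eq:union} and \eqref{eq:exceptional}, it is negligible that one of the first $\pi^{-2}$ moves starts in $B(n^3)$ and begins an exceptional descent. By Lemma \ref{lem:lateral} and Step 2, outside a negligible event, a walk with $\TT_{-n}<T_n$ therefore stays in $B(n^3)$ until $\TT_{-n}$, and none of its moves up to that time begins an exceptional descent.

By ($\ast$), such a walk contains a $J$-descent. Step 1 then produces nested $j$-descents for $j=J-1,\ldots,1$. Any site of the last one is blocked at all the levels $1,\ldots,J-1$. By Lemma \ref{lem:blocked} and \eqref{eq:loghyp}, the probability that $B(n^3)$ contains such a site is at most
$$
Cn^{3d}\big(C(\log n)^{-2500d^3}\big)^{J-1}=n^{3d-2500d^3/(4d+10)+o(1)} .
$$
Since $4d+10\le9d$, this is $o(n^{-250d^2})$.
\end{proof}

\subsection{Seed estimate}\label{sec:seed}

For $s<t$ put
$$
q_{s,t}(x):=P_{x,\omega}[\TT_s<T_t].
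$$
This function depends only on sites with height in $(s,t)$. A site $y$ is {\it anchored up to $t$} if some oriented path from $y$ reaches height at least $t$ and all its sites of height less than $t$ are open. By \eqref{eq:standing}, each oriented step raises the height by at least a fixed amount. So there is $C_0$ such that, for $t-s\ge1$,
\begin{equation}\label{eq:anchor}
1-q_{s,t}(y)\ge e^{-C_0(t-s)}\quad\text{if $y\cdot\ell>s$ and $y$ is anchored up to $t$.}
\end{equation}
For $a\in(0,1]$ and integers $L\ge2$, define
$$
\phi(L):=\sup\ \EE\left[\left(\frac{q_{s,s+L}(y)}{1-q_{s,s+L}(y')}\right)^{a},\ y'\text{ is anchored up to }s+L\right].
$$
The supremum is over $s\in\mathbb R$, over sites $y$ with height in $[s+L-1,s+L)$, and over sites $y'$ with height in $(s,s+1]$. The first lemma finds a height at which a slab can be cut in two.

\begin{lemma}\label{lem:cut}
Fix $\varepsilon\in(0,1/3]$. There is $c>0$ such that the following holds for large $L$, with $\lambda:=e^{-L^{3/2}}$. Let $0<t-s\le2L$, and let $I\subset[s+L/3,t-2]$ be an interval of length at least $\varepsilon L$. Let $V$ be a union of one or two balls of radius $L^3$ centered at sites with height in $(s,t)$. Let $V'$ be the union of the concentric balls of radius $3L^3$. Outside an event of probability $e^{-cL}$, we have $\lambda_L\le\lambda$ on $V$, and there exist $m\in I\cap(s+\Z)$ and $y_1,y_2\in V'$ such that
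\begin{itemize}
\item[(i)] $y_1$ has height in $(m,m+1]$ and is anchored up to $t$, and $y_2$ has height in $[m-1,m)$;
\item[(ii)] every $x\in V$ with $|x\cdot\ell-m|\le1$ satisfies
$$
q_{s,t}(x)\le\frac{\theta+\lambda}{1+\theta},\qquad\text{where}\quad\theta:=\frac{e^{\sqrt L}}2\,\frac{q_{s,m}(y_2)}{1-q_{m,t}(y_1)} .
$$
\end{itemize}
\end{lemma}

\begin{proof}
The bound on $\lambda_L$ comes from Lemma \ref{lem:lateral}. Let $r:=\lfloor L^{1/(4d)}\rfloor$. We use integers $C_1,C_2,C_3$, depending only on $d$ and $\ell$ and chosen large in this order. Put $r':=dC_1r+2$.

\step{Step 1: choice of $m$.}
For a height $m$, set $\Delta_m:=C_3r$ if $V'\cap\{x:|x\cdot\ell-m|<C_3r\}$ is not $r$-sound. Otherwise let $\Delta_m$ be the least integer $k\ge C_3r$ such that, for some $x\in V'$ with $|x\cdot\ell-m|\le1$, no site of $x+\Sigma_r$ is anchored up to $m+k$. If there is no such $k$, set $\Delta_m:=\infty$.

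The event $\{\Delta_m=k\}$ depends only on heights in $(m-C_3r,m+k)$. By \eqref{eq:perc}, it has probability at most $CL^{3d}e^{-ck}$. Since $r/\log L\to\infty$, there is $c'>0$ such that, for large $L$ and all $m$,
$$
\sum_{k<\infty}e^{c'(k+C_3r)}\,\PP[\Delta_m=k]\le\frac12 .
$$
Start at the smallest $m\in I\cap(s+\Z)$, and replace $m$ by $m+\Delta_m+C_3r$ as long as $\Delta_m<\infty$. Successive failures involve disjoint sets of sites. So the search leaves $I$ with probability at most $e^{-c'(\varepsilon L-1)}\sum_{i\ge1}2^{-i}$.

From now on, $m\in I$ and $\Delta_m=\infty$. Among the sites of $V'$ allowed by (i), let $y_1$ minimize $1-q_{m,t}$ and let $y_2$ maximize $q_{s,m}$. Step 2 shows that candidates for $y_1$ exist. Let $V''$ be the set of sites within distance $L^3$ of $V$. The constant $C_3$ is chosen so that the cubes used below lie in the $r$-sound region.

\step{Step 2: moving forward.}
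Let $x\in V''$ with $|x\cdot\ell-m|\le1$. The sites of $x+\Sigma_r$ have height at most $m$, and one of them starts an infinite open oriented path. Let $y$ be the first site of this path with height above $m$. Together with the next $2r$ sites of the path, it forms an open connected subset of $Q(x,C_1r)$ of diameter at least $r$. By Lemma \ref{lem:connect}(ii),
\begin{equation}\label{eq:up}
P_{x,\omega}[T_t<\TT_{m-r'}]\ge e^{-Cr^d}\big(1-q_{m,t}(y_1)\big)=:\pi_+ .
\end{equation}

\step{Step 3: moving backward.}
Let $z\in V''$ have height in $(m-r'-1,m-r']$. By the maximum principle, the connected component of $z$ in $\{q_{s,m}\ge q_{s,m}(z)\}$ is not contained in $Q(z,r-1)$. So it contains a connected set $A\subset Q(z,r)$ of diameter at least $r$. All heights in $A$ are less than $m$, because $q_{s,m}(z)>0$.

The cube $Q(z,C_2r)$ lies above height $s$ and contains a segment of diameter $r$ with heights at least $m$. Lemma \ref{lem:connect}(i) gives an open path in this cube from the segment to $A$. Let $y$ be the site which follows the last site of height at least $m$ on the path. Then $y$ has height in $[m-1,m)$, and following the path shows that $q_{s,m}(y)\ge e^{-Cr^d}q_{s,m}(z)$. Hence
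\begin{equation}\label{eq:down}
q_{s,m}(z)\le e^{Cr^d}q_{s,m}(y_2)=:\pi_- .
\end{equation}

\step{Step 4: conclusion.}
Start the walk at $x\in V$ with $|x\cdot\ell-m|\le1$, and divide it into rounds. In a round the walk runs until its height is at least $t$ or at most $m-r'$. In the second case it goes on until its height is at most $s$ or at least $m$, and in the latter case a new round begins.

Let $N$ be the expected number of rounds which begin before the walk leaves $B(x,L^3)$. By \eqref{eq:up}, $1-q_{s,t}(x)\ge\pi_+N$. By \eqref{eq:down}, $q_{s,t}(x)\le\pi_-N+\lambda$. Since $\pi_-/\pi_+\le\theta$ for large $L$, we obtain $q_{s,t}(x)\le\theta(1-q_{s,t}(x))+\lambda$, which is (ii).
\end{proof}

\begin{proposition}[Seed estimate]\label{prop:seed}
There are $a_*>0$ and $L_*$ such that, for all $a\le a_*$ and all integers $L\ge L_*$,
$$
\phi(L)\le L^{7d}e^{a\sqrt L}\max_{L/3\le k\le2L/3}\phi(k)\phi(L-k)+2e^{-aL}.
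$$
\end{proposition}

\begin{proof}
Let $s,y,y'$ be as in the definition of $\phi(L)$, and let $t:=s+L$. Apply Lemma \ref{lem:cut} with $I=[s+L/3,s+2L/3]$ and $V=B(y,L^3)\cup B(y',L^3)$. By \eqref{eq:anchor}, the exceptional event contributes at most $e^{aC_0L-cL}$ to the expectation. This is at most $e^{-aL}$ if $a_*$ is small.

Outside that event, stop the walks from $y$ and $y'$ when they reach height $m$. This gives
$$
q_{s,t}(y)\le q_{m,t}(y)\frac{\theta+\lambda}{1+\theta}+\lambda,\qquad
1-q_{s,t}(y')\ge\big(1-q_{s,m}(y')-\lambda\big)\frac{1-\lambda}{1+\theta}.
$$
The factor $1+\theta$ cancels in the quotient. If $y'$ is anchored up to $t$, it is anchored up to $m$. Then \eqref{eq:anchor} bounds both $\theta$ and $1/(1-q_{s,m}(y'))$ by $e^{CL}$. As $\lambda=e^{-L^{3/2}}$, we get for large $L$
$$
\frac{q_{s,t}(y)}{1-q_{s,t}(y')}\le e^{\sqrt L}\ \frac{q_{m,t}(y)}{1-q_{m,t}(y_1)}\ \frac{q_{s,m}(y_2)}{1-q_{s,m}(y')}+e^{-L}.
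$$
Raise this to the power $a$, and bound the first term by the sum over the at most $L^{7d}$ possible values of $(m,y_1,y_2)$. For fixed values, the first quotient and the anchoring of $y_1$ up to $t$ depend on heights in $(m,t)$. The second quotient and the anchoring of $y'$ up to $m$ depend on heights in $(s,m)$. So the expectation factorizes.
\end{proof}

\subsection{Recursion}\label{sec:rec}

\begin{lemma}\label{lem:rec}
Assume \eqref{eq:loghyp}. There is $c_*>0$ such that $\EE[q_{s,s+L}(y)]\le Ce^{-c_*L}$ for all $s\in\mathbb R$, all integers $L\ge2$ and all $y$ with height in $[s+L-1,s+L)$.
\end{lemma}

\begin{proof}
Let $\eta:=1/(8d)$, let $L_0$ be a large integer, and take $a:=L_0^{\eta-1}$.

\step{Step 1: the initial scales.}
We claim that $\phi(L)\le L^{-9d}$ for $L_0\le L\le3L_0$. Let $s,y,y'$ be as in the definition of $\phi(L)$, and write $q:=q_{s,s+L}$.

Put $n:=\lceil L^{\eta/2}\rceil$. By Proposition \ref{prop:poly} and Lemma \ref{lem:lateral}, the following holds outside an event of probability $CL^{3d}n^{-250d^2}\le L^{-10d}$. We have $\lambda_L(y)\le e^{-L^{3/2}}$, and a move of size $n$ from any site of $B(y,L^3)$ goes down with quenched probability at most $1/10$. Then $2^{-X\cdot\ell/n}$, observed at the starts of moves until one of them lies outside the ball, is a supermartingale, because $\frac12+\frac4{10}<1$. To reach height $s$, some move must start at height at most $s+n$. Therefore
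$$
q(y)\le2^{-(L-n-1)/n}+e^{-L^{3/2}}\le\exp\big(-\tfrac12L^{1-\eta/2}\big).
$$

Next put $r:=\lfloor L^{2\eta}\rfloor$. If $y'$ is anchored up to $s+L$, the walk from $y'$ follows an open oriented path to a height above $s+3dr$ with probability at least $e^{-Cr}$. Apply Lemma \ref{lem:forward} at the at most $Cr^d$ possible endpoints. Outside an event of probability $e^{-cr}$, if $y'$ is anchored then $1-q(y')\ge e^{-Cr^{d+1}}\ge e^{-\sqrt L}$.

Using \eqref{eq:anchor} on this last exceptional event, we find
$$
\phi(L)\le e^{a\sqrt L}\Big(\exp\big(-\tfrac a2L^{1-\eta/2}\big)+L^{-10d}\Big)+e^{aC_0L-cr}.
$$
Since $L^\eta\le aL\le3L^\eta$ and $a\sqrt L\le1$, the claim follows for large $L_0$.

\step{Step 2: induction.}
Let $f(L):=3a\sqrt L+8d\log L$. We show that
\begin{equation}\label{eq:induction}
\phi(L)\le\exp\big(-L/L_0-f(L)\big)\quad\text{for all }L\ge L_0 .
\end{equation}
For $L\le3L_0$ this follows from Step 1. Let $L>3L_0$ and $L/3\le k\le2L/3$. Since $\sqrt{1/3}+\sqrt{2/3}>4/3$, for large $L_0$ we have
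$$
f(k)+f(L-k)-f(L)\ge a\sqrt L+7d\log L+\log2 .
$$
By the induction hypothesis, the first term in Proposition \ref{prop:seed} is at most half the right-hand side of \eqref{eq:induction}. The same holds for the term $2e^{-aL}$ when $L_0$ is large, because $aL=L_0^\eta\,L/L_0\ge L^\eta$.

\step{Step 3: removing the anchor.}
Take a translate of $\Sigma_L$ with heights in $[s-CL,s]$. By \eqref{eq:perc}, it starts an infinite open oriented path with probability at least $1-Ce^{-cL}$. This path contains an anchored site $y'$ with height in $(s,s+1]$, which belongs to a deterministic set of at most $CL^d$ sites. Since $q(y)\le\big(q(y)/(1-q(y'))\big)^a$, we conclude that
$$
\EE[q_{s,s+L}(y)]\le CL^d\phi(L)+Ce^{-cL}.\qedhere
$$
\end{proof}

\subsection{Final step in the proof of Theorem \ref{thm:main}}\label{sec:final}
\mbox{}

\step{Step 1: one direction.}
Assume \eqref{eq:standing} and \eqref{eq:loghyp}. We prove \eqref{eq:goal} for $\ell'=\ell$. For a large integer $L$, apply Lemma \ref{lem:cut} with $s=-L$, $t=\varepsilon L$, $I=[-\varepsilon L-1,-1]$ and $V=B(L^3)$. Outside an event of probability $e^{-cL}$, \eqref{eq:anchor} gives
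$$
q_{-L,\varepsilon L}(0)\le\theta+2\lambda\le e^{\sqrt L+C_0(2\varepsilon L+1)}\sum_{m,y_2}q_{-L,m}(y_2)+2\lambda .
$$
The sum runs over the polynomially many possible values of $m$ and $y_2$. By Lemma \ref{lem:rec}, each term has mean at most $Ce^{-c_*L/2}$. Fixing $\varepsilon$ small enough, we get $P_0[\TT_{-L}<T_{\varepsilon L}]\le e^{-cL}$.

Let $L_k:=2^kL$ for $k\ge0$. From time $T_{L_k-L}$, let the walk make $\lceil1/\varepsilon\rceil$ successive attempts to rise by $\varepsilon L_k$ before falling by $L_k$. If they all succeed, it reaches height $L_{k+1}-L$ before height $-L$. By \eqref{eq:union} and Lemma \ref{lem:lateral},
$$
P_0\big[T_{L_k-L}<\TT_{-L}<T_{L_{k+1}-L}\big]\le CL_k^{3d}e^{-cL_k}+e^{-cL_k^2}.
$$
Summing over $k$ gives $P_0[\TT_{-L}<\infty]\le Ce^{-cL}$.

\step{Step 2: a neighborhood of directions.}
Now let $\ell$ be arbitrary. If the walk is ballistic in direction $\ell$, then by (F3) it is ballistic in all directions of an open set $O\ni\ell$. If instead $(\mathrm{Log})_{M'}|\ell$ holds, let $O$ be an open neighborhood as in that condition. By (F1), the walk is then transient in all directions of $O$.

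Choose linearly independent $\ell_1,\ldots,\ell_d\in O$, each a multiple of an integer vector without zero coordinates, such that $\ell$ lies in the open cone they span. After reflecting coordinates, each $\ell_i$ satisfies \eqref{eq:standing}. It also satisfies \eqref{eq:loghyp}, by Proposition \ref{prop:balllog} in the first case and by assumption in the second. So Step 1 applies to each $\ell_i$.

If $\ell'=\sum_i\alpha_i\ell_i$ with all $\alpha_i>0$, then $X_n\cdot\ell'\le-L$ implies $X_n\cdot\ell_i\le-L/\sum_j\alpha_j$ for some $i$. This proves \eqref{eq:goal} in a neighborhood of $\ell$, and hence $(T)|\ell$.

\step{Step 3: the remaining implications.}
It is clear that $(T)\Rightarrow(T')\Rightarrow(T)_\gamma\Rightarrow(P)_M$. It remains to derive $(\mathrm{Log})_{M'}|\ell$ from $(P)_M|\ell$ with $M\ge2d+3$. Let $\ell'$ lie in an open set $O$ on which the polynomial bound holds. Write it as a combination, with positive coefficients, of linearly independent $\ell_1,\ldots,\ell_d\in O$.

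For large $n$, cut the walk into moves of size $\sqrt n$ with respect to $\ell_i$. As long as these all go up, at most $\sqrt n+1$ of them start before the walk leaves $B(n)$. By \eqref{eq:union}, outside an event of probability $Cn^{d+1/2-M/2}\le C/n$, none of the sequences $X_k\cdot\ell_i$ falls by more than $2\sqrt n$ up to the exit from $B(n)$.

In that case, at the exit from $B(n/2)$ all the $X_k\cdot\ell_i$ are at least $-2\sqrt n$, and one of them is at least $cn$. Hence $X_k\cdot\ell'>0$ between the exits from $B(n/2)$ and $B(n)$. Summing over the powers of two $n\ge L$, we obtain $P_0[\TT^{\ell'}_{-L}<\infty]\le C/L$. This implies $(\mathrm{Log})_{M'}|\ell$ and completes the proof. \qed

\end{document}
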